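# The Landau–Ginzburg/Calabi–Yau correspondence in all genera for Fermat hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Shen and Zhou proved the all-genus LG/CY correspondence for the numerical invariants of the Fermat cubic. We prove it for $W=x_1^r+\dots+x_r^r$ with group $\mu_r$, for every $r\ge3$, as an identity of classes on $\overline M_{g,n}$. The case $r=5$ is the Chiodo–Ruan conjecture for the quintic threefold.

## 1. Results

### 1.1 What was known

Let $X=\{W=0\}\subset\mathbb P^{r-1}$. Chiodo and Ruan [CR] conjectured that the Gromov–Witten theory of $X$ and the FJRW theory of $(W,\mu_r)$ agree in all genera, after analytic continuation and a quantized symplectic transformation. The best previous results I know are:

* genus zero, for $r=5$ [CR] and for all $r$ [CIR];
* genus one, for $r=5$ [GR];
* all genera for $r=3$, for integrals against $\psi$-classes [LSZ] (see [HS] for the other Fermat elliptic curves).

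The all-genus results [KS, IMRS] concern maximal symmetry groups, where the theories are generically semisimple. For the quintic, polynomiality [CGL] and the conifold gap on both sides [CGYZ] are known, but to my knowledge the correspondence was open in every genus $g\ge2$.

### 1.2 Statement

Degrees are complex degrees, and $\deg z=1$. In an insertion, $z$ stands for $-\psi$. Forgetful maps to $\overline M_{g,n}$ are denoted $p$.

Let $V^+=\mathbb C[H]/(H^{r-1})$ with pairing $\int_X$. Let $\Lambda^+_{g,n}(Q)$ be the Gromov–Witten classes of $X$, with Novikov variable $Q$.

Let $V^-=\bigoplus_{j=0}^{r-2}\mathbb C\phi_j$, with $\deg\phi_j=j$ and $(\phi_i,\phi_j)=-\delta_{i+j,r-2}/r$. Let $\mathcal S_{g,\vec j}$ be the stack of roots $L^r\cong\omega_{\log}$ with ages $(j_i+1)/r$. It carries the virtual class of [CLL], which is $e(R^1\pi_*L)^r$ in genus zero. Put
$$\Lambda^-_{g,n}(\tau)(\phi_{j_1},\dots,\phi_{j_n})=(-1)^{g-1}\sum_{m\ge0}\frac{\tau^m}{m!}\,p_*[\mathcal S_{g,(\vec j,1^m)}]^{\rm vir}.$$
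By [CLL] these are the narrow FJRW classes, up to a rescaling of the basis and a factor $(\text{const})^{g-1}$.

Define
$$A_d(h)=\frac{\prod_{m=1}^{rd}(-rh-mz)}{\prod_{m=1}^d(h+mz)^r},\qquad B_k=\frac{\prod_{0<m<k/r,\ m\in k/r+\mathbb Z}(-mz)^r}{(k-1)!\,z^{k-1}}\,\phi_{k-1},$$
where indices are read mod $r$ and $\phi_{r-1}=0$. With $s=q^{-1/r}$, the $I$-functions are
$$I^+=z\sum_{d\ge0}q^{d+H/z}A_d(H)=y_+(z+\tau_+H+\cdots),\qquad I^-=z\sum_{k\ge1}s^kB_k=y_-(z\phi_0+\tau_-\phi_1+\cdots).$$
They lie on the genus-zero Lagrangian cones of the two theories [G1, CIR]. Set
$$\Omega^+_{g,n}=y_+^{2-2g-n}\Lambda^+_{g,n}\big((-1)^re^{\tau_+}\big),\qquad \Omega^-_{g,n}=y_-^{2-2g-n}\Lambda^-_{g,n}(\tau_-).$$

Write $\theta=q\partial_q$. Let $S^\pm=1+O(1/z)$ be the genus-zero fundamental solutions, characterized by $S^\pm(z\theta)^jI^\pm\in zV^\pm[z]$ for all $j$. The components of either $I$-function form a basis of solutions of
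$$\Big(\theta^{r-1}-(-1)^rrq\prod_{j=1}^{r-1}(r\theta+j)\Big)I=0 .$$

Fix any path $\Gamma$ in $\mathbb C\setminus\{0,(-r)^{-r}\}$ from near $0$ to near $\infty$, and denote continuation along it by a tilde. Then $\tilde I^+=\mathbb U I^-$ for a unique degree-preserving $\mathbb U(z)$ independent of $q$. This is the genus-zero transformation. Put
$$U=\tilde S^+\,\mathbb U\,(S^-)^{-1}.$$

A *system* on $V'$ is a collection of $S_n$-equivariant maps $V'^{\otimes n}\to H^*(\overline M_{g,n})$, for $n\ge1$ and $2g-2+n>0$. An *isometry* is an invertible $R\in\operatorname{Hom}(V,V')[[z]]$ with $R(z)R(-z)^*=1$.

Givental's action [G2, PPZ] produces a system $R\star\Omega$ on $V$. It is the sum over stable graphs with $\Omega$ at the vertices, $R$ on the legs, and
$$\frac{R(z)R(w)^*-1}{z+w}$$
on the edges. Expanding the edge term shows that $(TR)\star\Omega=R\star(T\star\Omega)$ for arbitrary systems.

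**Theorem 1.** *Let $r\ge3$. Every $\Omega^+_{g,n}$ converges near $q=0$ and continues meromorphically along $\Gamma$. Every $\Omega^-_{g,n}$ converges for small $s\neq0$. The operator $U$ is an isometry, and in all genera*
$$\boxed{\ \Omega^-=U\star\tilde\Omega^+\ }$$

After integration against $\psi$-classes, $\star$ becomes Givental's quantization. Theorem 1 then gives the ancestor form of the conjecture $\mathcal D^{\rm GW}\propto\widehat{\mathbb U}\,\mathcal D^{\rm FJRW}$. The unmarked potentials of genus $g\ge2$ are recovered by the dilaton equation.

**Theorem 2.** *Let $\iota$ be any linear isometry from the broad FJRW sector to $H^{r-2}_{\rm prim}(X)$. Then Theorem 1 holds on the full state spaces, with $U\oplus\iota$ in place of $U$.*

**Corollary 3.** *For $r=3$, the Cayley-transform identity of [LSZ, Theorem 1] holds in $H^*(\overline M_{g,n})$, before integration.*

### 1.3 Method

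We use the Mixed-Spin-P (MSP) fields of [CLLL1, CLLL2]. Their classes are Laurent polynomials in two Novikov variables. Localization expresses them through $\Omega^+(q_+)$ and $\Omega^-(q_-)$, where $q_\pm$ are the roots of a quadratic equation. A loop exchanging the roots fixes the Laurent polynomials, and so compares the two theories. Fixed loci that couple the two phases are not computed: we show that they contribute only in higher degree.

The summation of graphs follows Givental [G2], as does [CGL]. The stationary phase computation follows work on projective bundles [Br, IK]. Section 3 adapts the dimension count of [CL], but does not use the vanishing theorem proved there.

## 2. MSP fields

An MSP field consists of a pointed twisted curve $C$, line bundles $L,N$, and sections
$$\varphi\in H^0(L)^r,\quad\rho\in H^0(L^{-r}\otimes\omega_{\log}),\quad\nu_1\in H^0(L\otimes N),\quad\nu_2\in H^0(N).$$
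The pairs $(\varphi,\nu_1)$, $(\rho,\nu_2)$ and $(\nu_1,\nu_2)$ are nowhere zero, $L$ is representable, and the automorphism group is finite. A marking is either *ordinary*, with $\rho=0$ there, or an orbifold point of type $\phi_j$. Put $d_0=\deg(L\otimes N)$ and $d_\infty=\deg N$.

We use three foundational results.

1. MSP fields with fixed discrete data form a separated Deligne–Mumford stack $\mathcal W$. Relative to the stack of $(C,L,N)$, it has a perfect obstruction theory given by $R\pi_*$ of the four bundles. The cosection $d(\rho W(\varphi))$ has proper degeneracy locus. For $r=5$ this is [CLLL1]. The constructions do not depend on $r$. For general $r$, separatedness and properness are the case $S=\{\varphi_i\nu_2^2,\nu_1\nu_2,\nu_1^{2r}\rho\}$, $1/r<A<2/r$ of [CGLLZ, Theorems 2.4, 2.5 and Appendix A]; compare [Lei, §2.2].
2. Virtual pullback and torus localization hold for cosection-localized classes [CKL].
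3. Stable maps to $\mathbb P^{r-1}$ with a field $\rho$ have localized class $(-1)^{rd+1-g}[\overline M_{g,n}(X,d)]^{\rm vir}$ [CJW].

Let $\mathbb C^*$ scale $\nu_1$, and specialize its weight to $-1$. Write $e_u$ for the Euler class with weight $u$. We weight $\mathcal W$ by $q_0^{d_0}q_\infty^{d_\infty}$ and put $\xi=q_\infty^{1/r}$. The fixed loci are described as in [CLLL2].

**Vertices** are the connected components of the fixed part of the curve. They lie at three levels.

| Level | State space and pairing | Vertex class |
|---|---|---|
| $0$: $\nu_1=0$ | $V_0=V^+$, $\ \int_X\frac{\gamma\gamma'}{1-H}$ | $q_0^d(-1)^{rd+1-g}[\overline M_{g,n}(X,d)]^{\rm vir}/e_{-1}(R\pi_*L)$ |
| $1$: $\varphi=\rho=0$ | $V_1=\mathbb C\mathbf 1_1$, $\ (\mathbf 1_1,\mathbf 1_1)=-r$ | a Hodge class, equal to $-r$ in genus zero |
| $\infty$: $\nu_2=0$ | $V_\infty=V^-$, $\ +\delta_{i+j,r-2}/r$ | $\xi^{2-2g-n}[\mathcal S_{g,\vec j}]^{\rm vir}/e_1(R\pi_*L^{-1})$ |

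Let $V=V_0\oplus V_1\oplus V_\infty$. Subscripts $0,1,\infty$ denote components. Every element of $V$ is the restriction of an MSP insertion, because $c_1(L)$ at an ordinary marking equals $H$ at level $0$ and $1$ at level $1$.

**Edges** are the components on which the torus acts nontrivially. We regard a smooth unmarked end $y$ of an edge as marked. At levels $0$ and $1$ the marking is ordinary. At level $\infty$ it has type $\phi_0$, after we replace $(L,N)$ by $(L(y/r),N(-y/r))$. Then $\omega_{\log}$ is trivial on every edge, and there are three types:

* type $01$, with $\rho=0$ and $\deg L=d\ge1$;
* type $1\infty$, with $\varphi=0$ and $\deg N=k/r>0$;
* type $0\infty$, with $\varphi$ and $\rho$ nowhere zero.

The tangent weights at the two ends of a coarse edge are opposite. The weight is $\alpha=(H-1)/d$ at the level-$0$ end of type $01$, and $\alpha=r/k$ at the level-$\infty$ end of type $1\infty$.

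A node between two edges therefore has weight zero only when it joins these two types at level $1$, with $k=rd$. Such a pair is a degeneration of an edge of type $0\infty$. We count it as one edge, and call all these edges *long*. Long edges form a smooth stack of dimension $r$, since their fixed deformations are unobstructed and have dimension $r$.

Edges of type $01$, and edges of type $1\infty$ with $r\nmid k$, are *narrow*. An oriented narrow edge $e$ from level $\ell$ to level $\ell'$ has a weight $\alpha_e$ at its start. It contributes an operator $C_e:V_{\ell'}\to V_\ell$, and the reversed edge contributes $C_e^*$. For the two types, with $l=\lfloor k/r\rfloor$,
$$C_e\mathbf 1_1=\frac{q_0^d}{d}\,\frac{\prod_{m=1}^{rd}(-rH+m\alpha)}{(d-1)!\,\alpha^{d-1}\prod_{m=1}^d(H-m\alpha)^r},\qquad C_e\mathbf 1_1=\frac{r\xi^k}{k}\,\frac{\prod_{m=1}^l(1-m\alpha)^r}{l!\,\alpha^l\,(k-1)!\,(-\alpha)^{k-1}}\,\phi_{k-1}.\tag{1}$$
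Here $d$ and $k$ are the orders of the automorphism groups. The products are the moving weights of $H^1$ and $H^0$ of the field bundles, with one index raised by the pairing. Functions of $\alpha_e$ are always Taylor-expanded in $H$, which acts at the level-$0$ end of $e$.

An unmarked end with tangent weight $z$ contributes as the insertion
$$\mathbf v(z)=z\mathbf 1_0+z\mathbf 1_1+\frac{\xi z}{1+z/r}\phi_0 .$$
The factor $z$ comes from the extra infinitesimal automorphism. At level $\infty$, the original $N$ has degree larger by $1/r$ and one more section, of weight $1+z/r$. There is one exception: the edge with $k=1$ and unmarked level-$1$ end is unstable, and does not occur.

Let $c$ be a variable and put $c'=c+(-1)^rr!\,q_0$. Define the system
$$\Omega^M_{g,n}(\vec\gamma)=\sum_{m,d_0,d_\infty}\frac{c'^{\,m}}{m!}\,q_0^{d_0}q_\infty^{d_\infty}\;p_*\big(\vec\gamma\cap[\mathcal W]^{\rm vir}\big),$$
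where $\mathcal W$ has $m$ extra ordinary markings.

**Lemma 4.** *Each $\Omega^M_{g,n}$ is a polynomial in $q_0,\xi^{\pm1},c$. So is each genus-zero two-point descendant series defined in the same way.*

*Proof.* On fixed curves $d_0\ge0$. Also $rd_\infty\ge-2g-n$, because a stable level-$\infty$ vertex contributes $2-2g_v-n_v$ and each adjacent edge contributes at least $1$.

By Riemann–Roch, the virtual dimension is $d_0+d_\infty+m$ plus a constant depending on $g$ and the first $n$ markings. Hence the proper equivariant pushforward vanishes when $d_0+d_\infty+m$ is large. ∎

## 3. Blocks

Delete the level-$1$ vertices and the narrow edges from a localization graph. We call the remaining connected pieces *blocks*. A block is *irregular* if it is not a single vertex.

At a special point of level $0$ or $\infty$ without monodromy, $(\varphi,\rho)$ takes a value in
$$P_0=\operatorname{Tot}\mathcal O_{\mathbb P^{r-1}}(-r)\qquad\text{or}\qquad P_\infty=[\mathbb C^r/\mu_r].$$
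By the normalization sequence, the stack of a block is the fibre product over these spaces of the stacks of its vertices and edges, compatibly with obstruction theories.

We need the corresponding statement for localized classes. Cut at a separating node $y$, so that the stack is $F=F'\times_PZ$, and suppose that $Z$ is proper. By the residue theorem, both evaluation maps land in $Y=\{\rho W(\varphi)=0\}\subset P$.

The relative obstruction theory of $\mathrm{ev}:F'\to P$ governs deformations fixing the value at $y$. The usual formula defines a cosection on it. On the degeneracy locus $F'^-$, we have $\rho=0$ at level $0$, $\varphi=0$ at level $\infty$, and all long edges are broken. So $F'^-$ is proper.

After base change to a resolution of $Y$, the form $\rho W(\varphi)$ has no pole at $y$. The cosection then descends to the absolute obstruction sheaf as for closed curves, and cone reduction applies. A proper surjection induces a surjection of normal cones, so cone reduction also holds for $F'\to Y$.

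Thus [CKL, §2.2] gives localized pullbacks $\mathrm{ev}^!$ for all stacks over $Y$. They commute with proper pushforward, and
$$[F]^{\rm vir}=\mathrm{ev}^![Z]^{\rm vir}\quad\text{in }A_*(F'^-\times_PZ).\tag{2}$$

This has two consequences.

**(G)** *If $Z$ maps to the zero section $\mathbb P^{r-1}\subset P_0$, it acts on $F'$ as an ordinary marking with an insertion.* Indeed, push forward to $\mathbb P^{r-1}$ and note that $\mathrm{ev}^![\mathbb P^{r-1}]$ is the class with $\rho(y)=0$. In particular, narrow edges act on every block through the operators (1). At level $\infty$ this is immediate, since gluing at a narrow node is a product.

**(V)** *If $[Z]^{\rm vir}$ is supported over finitely many points of $P$, then $F$ contributes zero.* We have $A_0(Y)_{\mathbb Q}=0$, because $Y$ is an affine cone modulo $\mu_r$, or is $\mathbb P^{r-1}\cup\operatorname{Tot}\mathcal O_X(-r)$. So by (2), $[F]^{\rm vir}$ pushes forward to zero in $F'^-\times Z$. The integrand and the map to $\overline M_{g,n}$ both factor through this product.

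Let $\mathfrak m=(q_0,\xi,c)$. Take an input $\mathbf t(z)\in\mathfrak mV[[z]]$ with $\mathbf t_\infty\in\xi\mathfrak mV_\infty[[z]]$. Let $\langle\!\langle f_1,\dots,f_n\rangle\!\rangle_g$ be the sum of the localization contributions of all blocks and level-$1$ vertices of genus $g$, with descendant insertions $f_i$ and any number $m$ of extra insertions $\mathbf t$, divided by $m!$. It is pushed forward to $\overline M_{g,n}$, or to a point in the unstable range.

Let $\Omega^{\rm loc}$ be the system obtained by taking $f_i\in V$. It does not mix $V_1$ with $V_0\oplus V_\infty$. Define $S$ by
$$(\gamma,S(z)\gamma')=(\gamma,\gamma')-\Big\langle\!\!\Big\langle\gamma,\frac{\gamma'}{z+\psi}\Big\rangle\!\!\Big\rangle_0 .$$

**Lemma 5.**

(a) *A block contributes zero if it contains an edge of type $1\infty$ with $r\mid k$, or a genus-zero vertex meeting exactly one long edge. In particular, irregular blocks of genus zero contribute zero.*

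(b) *In the stable range, $\langle\!\langle f_1,\dots,f_n\rangle\!\rangle_g=\Omega^{\rm loc}_{g,n}([Sf_1]_+,\dots,[Sf_n]_+)$. The right side uses the $\psi$-classes of $\overline M_{g,n}$.*

(c) *For homogeneous $\gamma_i\in V_0\oplus V_\infty$, the class $\Omega^{\rm loc}_{g,n}(\vec\gamma)$ lies in degrees at least*
$$\delta=(r-2)(g-1)+\sum\deg\gamma_i .$$
*Irregular blocks contribute only in degrees greater than $\delta$.*

*Proof.* (a) In the first case take $Z$ to be the edge. It maps to the origin of $P_\infty$, so (V) applies.

In the second case take $Z$ to be the vertex together with its long edge. On the vertex, each $\rho\varphi_i^r$ is a differential with at most one simple pole on a genus-zero curve, so it vanishes.

* At level $0$ this gives $\rho=0$. The long edge is then broken, so $Z$ is proper and lies over the origin of $P_\infty$. This case includes unstable vertices.
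* At level $\infty$ it gives $\varphi=0$, and again $Z$ is proper. Its virtual class is the class of the vertex times the Gysin pullback of $0\in P_\infty$ to the $r$-dimensional stack of long edges. The second factor is a zero-cycle.

In both cases (V) applies.

(b) The difference between the two $\psi$-classes at marking $i$ is the divisor where $i$ lies on a rational tail whose other markings are extra. By (a), in a contributing block such a tail lies within one vertex.

At level $0$ we have $\rho=0$ on the tail, and (G) splits it off. At level $\infty$ a narrow node splits as a product. If that node has no monodromy, then $\varphi=0$ on the tail and (V) gives zero. At level $1$, Hodge classes split as usual. So the divisor always contributes $\langle\!\langle\,\cdot\,,\cdot\,\rangle\!\rangle_0$, contracted by the pairing of $V$. Induction on the power of $\psi$ gives the formula.

(c) Forget all extra markings at level $0$, and all extra markings of type $\phi_0$. Keep one only on a vertex that would otherwise become unstable. By (a), such a vertex has genus zero, two long edges and nothing else. Call these vertices *idle*, together with the unstable vertices between two long edges.

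The fixed obstruction theory, the cosection and the values at the long edges are pulled back under this forgetful map. Hence so is the virtual class. The map to $\overline M_{g,n}$ also factors through it. Whatever the remaining integrand is, the contribution therefore has dimension at most that of the reduced virtual class, capped with the $\gamma_i$.

Consider a non-idle vertex with $b$ long edges and insertions of degrees $j$. At either level, Riemann–Roch gives it virtual dimension
$$(5-r)(g_v-1)+2b+\sum(1-j).$$
An idle vertex has dimension $r$, one more than $(5-r)(-1)+4$. Each long edge adds $r-2r$. The remaining extra markings on non-idle vertices have $j\ge1$.

Suppose there are $E$ long edges and $E'$ idle vertices. Since $g-1=\sum(g_v-1)+E$, the total dimension is at most
$$3g-3+n-\delta-E+E'.$$
In an irregular block, the vertex carrying $\gamma_1$ is not idle and meets a long edge. Hence $2E>2E'$. ∎

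## 4. Summing the graphs

By Lemma 5(a), the genus-zero brackets are those of the three vertex theories. Their Lagrangian cones consist of the points
$$J=\mathbf v+\mathbf t+\sum_\mu\Big\langle\!\!\Big\langle\frac{e_\mu}{z-\psi}\Big\rangle\!\!\Big\rangle_0e^\mu ,$$
where $e_\mu,e^\mu$ are dual bases. The tangent space at $J$ is $S^{-1}V[[z]]$. The genus-zero splitting relations give $S(z)S(-z)^*=1$ and
$$\frac{(\gamma,\gamma')}{u+u'}+\Big\langle\!\!\Big\langle\frac\gamma{u-\psi},\frac{\gamma'}{u'-\psi}\Big\rangle\!\!\Big\rangle_0=\frac{(S(-u)\gamma,S(-u')\gamma')}{u+u'}.\tag{3}$$

Let $f$ be a series whose coefficients are rational in $z$. Call $f$ *recursive* if the sum of its principal parts away from $z=0$ is
$$\mathsf Ef=\sum_{e\ \rm narrow}\frac{C_e\,f(-\alpha_e)}{z+\alpha_e}.$$

From now on, $\mathbf t$ is the total contribution of all *tails*. A tail is an extra marking, or a narrow edge followed by a genus-zero tree with only extra markings.

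The far end of the first edge of a tail is an unmarked point, an unstable vertex followed by another tail, or a stable vertex. These give the three terms of $J(-\alpha_e)$. We must subtract the one unstable tail, which would contribute
$$-\frac{r^2\xi}{z+r}\phi_0=\mathbf v_\infty-r\xi\phi_0 .$$
Hence
$$\mathbf v+\mathbf t=(z+c')(\mathbf 1_0+\mathbf 1_1)+r\xi\phi_0+\mathsf EJ.\tag{4}$$
This determines $J$ order by order. First $J_0$ and $J_1$ are determined by lower orders, and then $J_\infty/\xi$ is determined by $J_1$.

**Proposition 6.** *There is an isometry $R$ of $V$ with*
$$\Omega^M=R\star\Omega^{\rm loc}.$$
*The columns of $\Xi=S^{-1}R$ are recursive. At $z=\infty$ we have $\Xi=1+O(1/z)$, with coefficients polynomial in $q_0,\xi^{\pm1},c$.*

*Proof.* Treat blocks as vertices, and stabilize each localization graph. The contracted parts are tails and chains of genus zero, so they contain no contributing irregular block. For a chain of narrow edges $e_1,\dots,e_k$ put
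$$K=S(-\alpha_1)\,C_1\,\frac{S(\alpha_1)^*S(-\alpha_2)}{\alpha_2-\alpha_1}\,C_2\cdots C_k\,S(\alpha_k)^* .$$

Apply (3) at the intermediate vertices. At the surviving vertices apply Lemma 5(b), using $[S(z)/(z+\alpha)]_+=S(-\alpha)/(z+\alpha)$. A leg and an edge of the stable graph then contribute, respectively,
$$R(z)=1+\sum_{\rm chains}\frac K{z+\alpha_1}\qquad\text{and}\qquad\sum_{\rm chains}\frac K{(z+\alpha_1)(w-\alpha_k)} .$$

In each term of the second sum, the $k+1$ denominators add up to $z+w$. Multiply by $z+w$ and cancel one denominator at a time. This cuts the chain in two, and the result is $R(z)R(w)^*-1$. Setting $w=-z$ shows that $R$ is an isometry, and the graph sum is $R\star\Omega^{\rm loc}$.

Removing the first edge of each chain gives
$$R=1+\sum_e\frac{S(-\alpha_e)\,C_e\,\Xi(-\alpha_e)}{z+\alpha_e},$$
so $\Xi$ is recursive. Finally, localization and (3) identify $(\gamma',\Xi\gamma)-(\gamma',\gamma)$ with the genus-zero MSP series with insertions $\gamma$ and $\gamma'/(z-\psi)$. Lemma 4 gives the last claim. ∎

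## 5. The series $J$

Extend $A_d$ to $d<0$ by the identity $A_{d+j}(h)=A_d(h)A_j(h+dz)$. Then $A_d(H)=0$ in $V_0$ for $d<0$. Let $I=\sum I_\ell^{a,b}$, where
$$I_0^{a,b}=\frac{z\,q_0^aq_\infty^b\,A_{a-b}(H)}{b!\,z^b\prod_{m=1}^a(H-1+mz)},\qquad I_1^{a,b}=\frac{z\,q_0^aq_\infty^b\,A_{a-b}(1)}{a!\,b!\,z^{a+b}},$$
$$I_\infty^{a,b}=\frac{z\,q_0^aq_\infty^b\,B_{r(b-a)}}{a!\,z^a\prod_{0<m\le b,\ m\in b+\mathbb Z}(1+mz)}.$$
Here $a,b\in\mathbb Z_{\ge0}$, except that $b\in a+\frac1r\mathbb Z_{>0}$ in the last formula.

**Proposition 7.** $J=e^{c/z}I$.

*Proof.* By the uniqueness in (4), it suffices to check the polynomial part, the recursion, and membership of the cones. The factor $e^{c/z}$ preserves the last two properties.

*Polynomial part.* Each $I_\ell^{a,b}$ is $O(z^{1-a-b})$ at infinity. The finitely many terms with $a+b\le1$ give $I$ the polynomial part $(z+(-1)^rr!\,q_0)(\mathbf 1_0+\mathbf 1_1)+r\xi\phi_0$. So $e^{c/z}I$ has the polynomial part required by (4).

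*Recursion.* Use the identity for $A_{d+j}$, and also $B_{k-rj}=B_kA_j(-kz/r)$. Splitting each product at its vanishing factor and comparing with (1) gives
$$\operatorname*{Res}_{z=(1-H)/d}I_0^{a+d,b}=C_eI_1^{a,b},\qquad \operatorname*{Res}_{z=-r/k}I_\infty^{a,b+k/r}=C_eI_1^{a,b},\qquad \operatorname*{Res}_{z=r/k}I_1^{a,b+k/r}=C_e^*I_\infty^{a,b}.$$
Each right side is evaluated at the pole.

The only other nonzero poles are those of $I_1$ at $z=-1/d$. Substituting $H=1+dz$ gives the identity of rational functions
$$I_1^{a+d,b}=\frac{d\cdot C_e\mathbf 1_1}{H^{r-1}(H-1)}\;I_0^{a,b}.$$
This yields the required principal part, because on $V_0$
$$\frac{(\gamma,\gamma')}{-r}=\operatorname*{Res}_{H=0}\frac{\gamma\gamma'\,dH}{H^{r-1}(H-1)}.$$

*Cones.* Let $G(u)=e^{(u-u\log u)/z}u^{-1/2}(1-\frac z{12u}+\cdots)$ be the Stirling series satisfying $G(u+z)=G(u)/(u+z)$. By genus-zero quantum Riemann–Roch [CG, CZ], the cones at levels $0$ and $\infty$ are the untwisted cones multiplied by
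$$\Delta_0=G(H-1)^{-1},\qquad \Delta_\infty\phi_j=G\big(1-\tfrac{r-1-j}{r}z\big)^{-1}\phi_j .$$
At level $\infty$, the $\kappa$-class term of that formula moves the base point to $\xi z\,G(1+z/r)\Delta_\infty\phi_0$, which equals $\mathbf v_\infty$.

Put $\epsilon=q_0q_\infty$ and $\Phi(u)=\sum_{b\ge0}\frac{\epsilon^b}{b!\,z^b}G(u+bz)$. Let $\theta$ act with $\epsilon$ fixed. Comparing terms gives
$$I_0=q_0^{-H/z}\Delta_0\,\big(\Phi(-1+z\theta)I^+\big)(q_0),\qquad I_\infty=\Delta_\infty\,\big(\Phi(1-z\theta)I^-\big)(1/q_\infty).\tag{5}$$

The series $\Phi(u)$ is the normalized stationary phase expansion of
$$\int e^{(v+\epsilon/v-u\log v)/z}\,\frac{dv}v\tag{6}$$
at the critical point near $v=u$. To see this, expand in $\epsilon$; each term is Stirling's expansion of Hankel's integral. In particular, $z\log\Phi(u)$ is a power series in $z$.

For a power series $F$, the operator $\exp(F(z\theta,z)/z)$ takes families on a cone to families on the same cone [CCIT, proof of Theorem 4.6]. The reason is that $z^{-1}F(z\theta,z)f$ is tangent to the cone at $f$. So (5) places $I_0$ and $I_\infty$ on their cones.

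The same argument applies at level $1$, where the cone is that of a point. Indeed,
$$I_1=\frac{G(1+u)^r\,G(-r-ru-z)}{G(1)^r\,G(-r-z)}\;z\,e^{(q_0+q_\infty)/z},\qquad u=z(q_0\partial_{q_0}-q_\infty\partial_{q_\infty}).\qquad∎$$

It follows that $S=e^{-c/z}S|_{c=0}$. The chain formula then shows that **$R$ is independent of $c$**.

Define
$$D_0=zq_0\partial_{q_0}+(H-1,0,0),\qquad D_\infty=zq_\infty\partial_{q_\infty}+(0,0,1),$$
where the triples act on the three levels. Let $\mathsf I$ be the square matrix with columns $z^{-1}D_0^jI$ for $0\le j<r$, and $z^{-1}D_\infty^jI$ for $1\le j<r$.

**Lemma 8.** *At $c=0$ we have $\mathsf I=\Xi M$, where $M$ has entries in $\mathbb C[z,q_0,\xi^{\pm1}]$ and $\det M\ne0$.*

*Proof.* By the values of $\alpha_e$, both operators preserve recursiveness. By the cone property and the divisor equation, $S\mathsf I$ is regular at $z=0$.

A recursive $f$ with $Sf$ regular at $0$ is determined by its polynomial part. This follows by induction on the order, since $S-1$ and the $C_e$ vanish mod $\mathfrak m$. As $\Xi\equiv1$ mod $\mathfrak m$, it follows that $M=\Xi^{-1}\mathsf I$ is polynomial in $z$ at each order.

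At $z=\infty$, both $\Xi^{-1}$ and $\mathsf I$ have bounded degree in $z$, with coefficients polynomial in $q_0,\xi^{\pm1}$. For $\Xi^{-1}$ this is Proposition 6. For $\mathsf I$ it follows from $I_\ell^{a,b}=O(z^{1-a-b})$. So $M$ is polynomial.

For the determinant, set $q_0=0$, divide the $\phi_{k-1}$-row of $\mathsf I$ by $\xi^k$, and set $\xi=0$. The result is block triangular. One block expresses the basis $(h-1)^j$ of $\mathbb C[h]/(h^{r-1}(h-1))$. The other is, up to nonzero row factors, the Vandermonde matrix $((1+kz/r)^{j-1})$. ∎

## 6. Proof of Theorem 1

### 6.1 Two critical points of one phase

For $u=-1$, the critical points of (6) are the roots of $v^2+v=\epsilon$. They are $v_+=-1+O(\epsilon)$ and $v_-=\epsilon+O(\epsilon^2)$. Put
$$q_\pm=q_0/v_\pm,\qquad \kappa=(1+4\epsilon)^{-1/4},\qquad\sigma_\pm=2v_\pm+1=\mp\kappa^{-2}.$$
Then
$$q_\infty=\frac1{q_++q_-},\qquad q_0=-\frac{q_+q_-}{q_++q_-},\qquad\sigma_+=\frac{q_+-q_-}{q_++q_-}.\tag{7}$$

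Insert (6) in (5), and substitute $v\mapsto\epsilon/v$ in the second formula. Both become expansions of
$$\int e^{(v+\epsilon/v+\log v)/z}\,I^\pm(q_0/v)\,\frac{dv}v,$$
at $v_+$ and at $v_-$ respectively. With $v=v_\pm e^t$, the phase is $\sigma_\pm\cosh t-\sinh t+t+\log v_\pm$. Hence there is a single operator $\mathcal P(\sigma)\in1+z\,\mathbb C[\theta,\sigma^{-1}][[z]]$ such that
$$\begin{aligned}q_0^{(H-1)/z}I_0&=\Delta_0\;e^{(\sigma_+-\log q_+)/z}\,\sigma_+^{-1/2}\,(\mathcal P(\sigma_+)I^+)(q_+),\\ q_\infty^{1/z}I_\infty&=\Delta_\infty\;e^{(\sigma_--\log q_-)/z}\,\sigma_-^{-1/2}\,(\mathcal P(\sigma_-)I^-)(q_-).\end{aligned}\tag{8}$$

Call an operator *filtered* if it does not lower degree, and write $\operatorname{gr}$ for its degree-preserving part. Collecting the scalar exponentials in (8) gives
$$\begin{aligned}e^{-w_0/z}I_0&=\kappa\,(-q_0)^{-H/z}\,\bar\Delta_0\,(\mathcal P(\sigma_+)I^+)(q_+),\\ e^{-w_\infty/z}I_\infty&=\kappa\,\bar\Delta_\infty\,(\mathcal P(\sigma_-)I^-)(q_-).\end{aligned}\tag{9}$$
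The $\bar\Delta_\ell$ are constant filtered operators with $\operatorname{gr}\bar\Delta_\ell=1$. The exponents
$$w_0=\sigma_++1+\log(-v_+),\qquad w_\infty=\sigma_--1+\log(v_-/\epsilon)$$
are convergent series in $\epsilon$ without constant term.

### 6.2 Leading terms

For a system on $V_0\oplus V_\infty$ satisfying the bound of Lemma 5(c), let $\operatorname{gr}\Omega$ be its part of degree $\delta$. If $T$ is a filtered isometry, then
$$\operatorname{gr}(T\star\Omega)=\operatorname{gr}T\star\operatorname{gr}\Omega.\tag{10}$$
Indeed, the edge term has degree at least $r-3$, and gluing adds one. On the right side, the pairing of $V_0$ is replaced by its leading part $\int_X$.

**Lemma 9.** *The system $\operatorname{gr}\Omega^{\rm loc}$ does not mix $V_0$ and $V_\infty$. Moreover:*

* *on $V_0$, for all $c$, it equals $\kappa^{2-2g-n}\,\Omega^+(q_+)$;*
* *on $V_\infty$, at $c=-w_\infty$, it equals $(-1)^{g-1}\kappa^{2-2g-n}\,\Omega^-(q_-)$.*

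*The operators $S'_\ell=S_\ell|_{c=-w_\ell}$ are filtered, with*
$$\operatorname{gr}S'_0=S^+(q_+)(-q_0)^{H/z},\qquad \operatorname{gr}S'_\infty=S^-(q_-).$$

*Proof.* By Lemma 5(c), only single vertices contribute to $\operatorname{gr}\Omega^{\rm loc}$. At level $0$ their contribution is independent of $c$, by the string equation.

At $c=-w_\ell$, formula (9) shows that $\mathbf t_\ell$ has degree at least $1$. Its degree-one part is
$$(\kappa y_+-1)z+\kappa y_+(\tau_+-\log(-q_0))H\qquad\text{or}\qquad(\kappa y_--\xi)z\phi_0+\kappa y_-\tau_-\phi_1 .$$
By dimension, the leading terms involve only this part and the constant term of the inverse Euler class.

At level $0$ this leaves the Gromov–Witten theory of $X$ with $Q=(-1)^{r-1}q_0$. At level $\infty$ it leaves $\xi^{2-2g-n}[\mathcal S_{g,\vec j}]^{\rm vir}$. The dilaton and divisor equations give the two formulas. The same dimension count for two-point functions gives the statements about $S'_\ell$. ∎

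### 6.3 Convergence

Let $\mathcal O$ be the field generated over $\mathbb C$ by $q_0,\xi,\kappa$ and the coefficients of $(-q_0)^{-H/z}(\theta^jI^+)(q_+)$ and $(\theta^jI^-)(q_-)$. These generators are holomorphic on a fixed polydisc about $q_0=\xi=0$.

With the prefactors on the left of (8), $D_0$ and $D_\infty$ become the derivatives $zq_0\partial_{q_0}$ and $zq_\infty\partial_{q_\infty}$. So Lemma 8 gives a row $\mathcal D(v)$ with entries in $\mathbb C(q_0,\xi,v)[\theta]((z))$, *the same for both roots*, such that
$$\begin{aligned}R_0&=S_0'\,\kappa\,(-q_0)^{-H/z}\bar\Delta_0\,(\mathcal D(v_+)I^+)(q_+),\\ R_\infty&=S'_\infty\,\kappa\,\bar\Delta_\infty\,(\mathcal D(v_-)I^-)(q_-).\end{aligned}\tag{11}$$
Here $R_\ell:V[[z]]\to V_\ell[[z]]$ is a component of $R$.

Being filtered, $S'_\ell$ is a polynomial in $1/z$. Since $R_\ell$ is surjective, $S'_\ell$ is the only operator $1+O(1/z)$ that makes (11) regular at $z=0$. This is a finite linear system over $\mathcal O$. Hence $S'_\ell$, $R_0$ and $R_\infty$ have coefficients in $\mathcal O$.

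We do not need to control $R_1$. The rows orthogonal to $R_0$ and $R_\infty$ form a free module of rank one, defined over $\mathcal O[[z]]$. Choose a generator $R_1'$. The series $R_1'(z)R_1'(-z)^*$ is even and invertible. After dividing $R_1'$ by a suitable square root with constant term $1$, we may assume that this series is independent of $z$.

Rescale the pairing on $V_1$ accordingly. Then $R'=(R_0,R_1',R_\infty)$ is an isometry over $\mathcal O$, and it differs from $R$ only by a scalar series on $V_1$. Therefore
$$\Omega'=(R')^{-1}\star\Omega^M\tag{12}$$
agrees with $\Omega^{\rm loc}$ on $V_0\oplus V_\infty$, and does not mix this space with $V_1$. The graph sums are finite, so by Lemma 4 the system $\Omega'$ has coefficients in $\mathcal O[c]$.

A formal power series that is a quotient of convergent series is convergent. Apply this to the two expressions in Lemma 9, and restrict to $\xi=0$ and to $q_0=0$ respectively. There $q_+=-q_0$ and $s=\xi$. This proves that $\Omega^+$ and $\Omega^-$ converge.

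### 6.4 Monodromy

Choose a base point in the polydisc at which $q_+$ and $q_-$ are the two ends of $\Gamma$. Move $q_+$ along $\Gamma$. At the same time, move $q_-$ to the initial position of $q_+$, avoiding $0$, $(-r)^{-r}$ and $\pm q_+$.

By (7) this is a loop in $(q_0,q_\infty)$. By letting $q_-$ wind around $-q_+$, we arrange that $\xi$ also returns to its initial value. Every element of $\mathcal O$ continues meromorphically along this loop. By Lemma 9, $\Omega^+$ therefore continues along $\Gamma$.

The loop exchanges $v_+$ and $v_-$, and multiplies $\kappa$ by a number $\zeta$ with $\zeta^2=-1$. It takes $I^+(q_+)$ to $\mathbb UI^-(q_-)$. It takes $I^-(q_-)$ to $\mathbb U'I^+(q_+)$, for some degree-preserving $\mathbb U'$.

By (11), we get $\tilde R_0=T_0R_\infty$ and $\tilde R_\infty=T_\infty R_0$ with filtered operators $T_0,T_\infty$. Explicitly,
$$T_0=\zeta\,\tilde S_0'\,(-q_0)^{-H/z}\,\bar\Delta_0\,\mathbb U\,\bar\Delta_\infty^{-1}\,(S'_\infty)^{-1},\qquad\operatorname{gr}T_0=\zeta U .$$

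Now $T=\tilde R'(R')^{-1}$ is an isometry. By orthogonality it is the direct sum of $T_0$, $T_\infty$ and a scalar series on $V_1$. In particular, $\zeta U$ is an isometry $V_\infty\to V^+$. The pairings of $V_\infty$ and $V^-$ are opposite, so $U$ is an isometry $V^-\to V^+$.

By Lemma 4 the loop fixes $\Omega^M$. So (12) gives $R'\star\Omega'=\tilde R'\star\tilde\Omega'$, that is,
$$\Omega'=T\star\tilde\Omega' .$$
This is an identity of polynomials in $c$. Restrict it to insertions in $V_\infty$, take leading terms by (10), and set $c=-w_\infty$. Lemma 9 gives
$$(-1)^{g-1}\kappa^{2-2g-n}\,\Omega^-_{g,n}=\zeta^n\,(\zeta\kappa)^{2-2g-n}\,(U\star\tilde\Omega^+)_{g,n}.$$
Here we used that $2-2g-n$ is additive over the vertices of a stable graph. Since $\zeta^{2-2g}=(-1)^{g-1}$, the scalar factors cancel. This proves Theorem 1. ∎

## 7. Broad insertions and the cubic

*Proof of Theorem 2.* We use the monodromy argument of [ABPZ]. Both full theories are cohomological field theories, invariant under deformation of $W$. On the FJRW side this is [FJR, Theorems 4.1.8 and 4.2.2]. We rescale the full FJRW theory so that its narrow part is $\Lambda^-$.

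The broad sector and the primitive cohomology form isomorphic local systems $\mathsf H$ over the space of nondegenerate forms of degree $r$. The monodromy is Zariski dense in the full orthogonal or symplectic group of $\mathsf H$ [Be]. So both theories are invariant under that group.

Such a theory is determined by its classes without insertions from $\mathsf H$. Classes with an odd number of these insertions vanish. With $2k$ of them, an invariant multilinear form is determined by its values on invariant tensors. Those tensors are spanned by products of $k$ copies of the inverse pairing of $\mathsf H$.

Inserting one copy amounts to restricting a class of genus $g+1$ to the nonseparating boundary and subtracting the terms with insertions from $V^\pm$. Induction on $k$ proves the claim; a unit insertion may be added to keep $n\ge1$. The same reconstruction transfers convergence and continuation to the full theories.

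Since $\iota$ does not depend on $z$, it adds no edge term. So $(U\oplus\iota)\star\tilde\Omega^+$ is an invariant cohomological field theory, with unit $y_-\phi_0$. Its narrow part equals $\Omega^-$ by Theorem 1, and hence the full theories agree. ∎

*Proof of Corollary 3.* Oberdieck and Pixton [OP] prove that the Gromov–Witten classes of an elliptic curve lie in $H^*(\overline M_{g,n})\otimes\mathbb C[E_2,E_4,E_6]$, with weight $2\delta$. Their holomorphic anomaly equation says that the isometry $[\mathrm{pt}]\mapsto[\mathrm{pt}]+bz\cdot1$ acts through $\star$ by translating $-E_2/24$ by $b/2$.

For $r=3$, homogeneity forces $U$ to be such an isometry composed with
$$\phi_0\mapsto\mu\cdot1,\qquad\phi_1\mapsto-[\mathrm{pt}]/(3\mu),\qquad \mu=y_+/y_- .$$
The normalization of [LSZ] is $(-3)^{1-g}\Lambda^-$. With it, the scalars in Theorem 2 combine to $(-3\mu^2)^{-\delta}$.

Thus all FJRW classes are obtained from the Gromov–Witten classes by one ring homomorphism on $\mathbb C[E_2,E_4,E_6]$. This ring is generated by the genus-one primary series. On those, the homomorphism is the holomorphic Cayley transformation, by [LSZ]. ∎

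**A check of the constants.** For $r=3$ and $(g,n)=(1,1)$, Theorem 1 relates the genus-one potentials by
$$dF_1^-=dF_1^++\tfrac12\,d\log(y_+/y_-).$$
The elliptic curve has $F_1^+=-\frac12\log y_+-\frac1{24}\log\big(q^3(1+27q)\big)$. Since $y_-=s-s^4/162+\cdots$ and $\tau_-=s+\cdots$, we obtain $F_1^-=\text{const}+\tau_-^3/648+\cdots$. Hence $\langle\phi_1,\phi_1,\phi_1\rangle_{1,3}=1/108$. This is the value that [LSZ] obtain by intersection theory on three-spin curves. It is not used in the proof of Theorem 1.
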